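\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\too}{\longrightarrow}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
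\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\FM}{FM}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\theoremstyle{plain}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem*{corollaryintro}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{definitionintro}{Definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Semisimplicity of twisted cohomology]{Galois semisimplicity for the twisted cohomology of irregular varieties}
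\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a variety over a number field with a finite morphism to an abelian variety. We prove the Grothendieck--Serre semisimplicity conjecture, at all primes $\ell$, for the intersection cohomology of $X$ with coefficients in a general torsion local system of rank one. If the abelian variety is geometrically simple, only finitely many local systems are excluded. The main step is an open image theorem that compares Galois monodromy with the Tannaka group of sheaf convolution.
\end{abstract}

\subjclass[2020]{11F80, 14F20 (primary), 11G10, 14F17, 14F30, 14K12 (secondary)}
\keywords{Semisimplicity conjecture, irregular variety, Galois representation, Tate class, convolution, generic vanishing}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The known finiteness theorems for subvarieties of abelian varieties rest on the Galois representations given by cohomology with coefficients in rank one local systems. We show that these representations are semisimple once the local system is general. The variety is fixed and is not required to be generic in any sense.

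\subsection{The semisimplicity conjecture}
Faltings \cite{Fal83} proved three theorems about abelian varieties over a number field. Only finitely many have given dimension and given places of bad reduction, their Tate modules are semisimple, and the Tate module determines the isogeny class. The first theorem was extended to hypersurfaces in abelian varieties by Lawrence and Sawin \cite{LS}. Under numerical hypotheses, Kr\"amer and Maculan extended it to very irregular varieties and to varieties with globally generated cotangent bundle \cite{KM, KM25}. More recently a proof of Vojta's conjecture has been announced; see \cite[sect.~1.4]{Tur26}.

The other two theorems have not followed. Grothendieck and Serre conjectured that the $\ell$-adic cohomology of every smooth projective variety over a number field is semisimple. The known cases come mostly from abelian varieties, as for hyper-K\"ahler varieties (see \cite[app.~A]{TZ26}), from automorphic forms, or from sufficiently general members of a family with large monodromy. None of this applies to an arbitrary surface in an abelian threefold. In particular, the conjecture is open for the representations used by Kr\"amer and Maculan, who explain in \cite[sect.~1.6]{KM} that much of their work serves to get around it.

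\subsection{General characters}
Let $A$ be an abelian variety of dimension $g$ over a number field $K\subset\Qb\subset\bbC$, and let $B$ be its dual. Fix a very ample symmetric line bundle $\Theta$ on $B$. Its Rosati involution gives the norm $\|\psi\|=\tr(\psi\psi^\dagger)^{1/2}$ on $\End(B_{\Qb})$. A torsion character $\chi$ of $\pi_1(A(\bbC),0)$ defines a rank one local system $L_\chi$ with coefficients in $\Qb$, and a torsion point $x_\chi\in B(\Qb)$. Write $\omega(n)$ for the number of primes dividing $n$.

\begin{definitionintro}
A character $\chi$ of order $n$ is \emph{$c$-general} if $\psi(x_\chi)\neq0$ for all nonzero $\psi\in\End(B_{\Qb})$ with
\[ \|\psi\|\;\le\;(2+\omega(n))^c. \]
A statement holds \emph{for general $\chi$} if there is a $c>0$ such that it holds for all $c$-general torsion characters.
\end{definitionintro}

For fixed $c$, very few characters fail to be $c$-general:
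\begin{itemize}
\item If $A$ is geometrically simple, there are finitely many, because a nonzero $\psi$ has at most $\|\psi\|^{2g}$ points in its kernel.
\item For any $A$, those with $\omega(n)$ bounded, for instance those of prime power order, lie in finitely many proper algebraic subgroups of $B$.
\item For any $A$, their proportion among characters of order $n$ is $O(n^{-2+\varepsilon})$.
\end{itemize}

\subsection{Main results}
Let $X$ be a projective variety of pure dimension $d$ over $K$ with a finite morphism $X\to A$. For a prime $\ell$ and an embedding $\iota\colon\Qb\to\Qb_\ell$, an open subgroup of $\Gal(\Qb/K)$ acts on
\[ V_{\chi,\iota}(X)\;=\;\IH^d(X(\bbC),L_\chi)\otimes_\iota\Qb_\ell. \]
Here $\IH$ is intersection cohomology, which is ordinary cohomology if $X$ is smooth. For general $\chi$ it vanishes in all other degrees.

\begin{theoremintro}\label{A}
For general $\chi$, the representation $V_{\chi,\iota}(X)$ is semisimple for every prime $\ell$ and every $\iota$. If $A$ is geometrically simple, this therefore holds for all but finitely many torsion characters.
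\end{theoremintro}

No positivity or numerical condition is imposed. The theorem covers all very irregular varieties and all varieties with globally generated cotangent bundle. It also applies to the Stein factorization of the Albanese morphism of any variety of maximal Albanese dimension. For the tower of \'etale covers $X_n=X\times_{A,[n]}A$, we confine both the semisimplicity conjecture and the Tate conjecture to one finite level:

\begin{theoremintro}\label{B}
Let $A$ be geometrically simple, and let $X\subset A$ be smooth and geometrically connected, of positive dimension and with trivial stabilizer. There is an $m\ge1$ such that for every multiple $n$ of $m$ and every prime $\ell$, the cokernel of
\[ \rH^*(X_{m,\Qb},\bbQ_\ell)\too\rH^*(X_{n,\Qb},\bbQ_\ell) \]
is semisimple and every Tate class on $X_n$ comes from $X_m$.
\end{theoremintro}

We also obtain an analogue of Faltings' isogeny theorem.

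\begin{theoremintro}\label{C}
Let $X,X'\subset A$ be geometrically integral subvarieties with finite stabilizers that are not translates of each other over $\Qb$. Then for general $\chi$ and every $\iota$, the representations $V_{\chi,\iota}(X)$ and $V_{\chi,\iota}(X')$ are not isomorphic on any open subgroup.
\end{theoremintro}

\subsection{Open image}
These results follow from a theorem about an arbitrary morphism $Y\to A$, where $Y$ is smooth, projective and equidimensional over $K$. Convolution of perverse sheaves \cite{KW} attaches to it a connected semisimple group $G$, the \emph{convolution group}, which acts on $\rH^*(Y(\bbC),L_\chi)$ for general $\chi$. Let $H_{\chi,\iota}$ be the identity component of the Zariski closure of the Galois image on this space. It normalizes $G$, so it maps to the adjoint group $G^\ad$.

\begin{theoremintro}\label{D}
For general $\chi$ there is an embedding $\iota$ such that $H_{\chi,\iota}\to G^\ad$ is surjective.
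\end{theoremintro}

In the situation of theorem~\ref{A}, let $Y$ be a resolution of $X$ and let $G_X$ be the image of $G$ in $\GL(V_{\chi,\iota}(X))$. Theorem~\ref{A} is contained in the following statement.

\begin{corollaryintro}
For general $\chi$ and every $\iota$, the connected monodromy group of $V_{\chi,\iota}(X)$ is reductive, and its derived group is a subgroup of maximal rank of $G_X$. The derived group equals $G_X$ for at least one $\iota$, and for all $\iota$ if $G_X$ has only factors of type $\mathrm{A}$.
\end{corollaryintro}

For example, let $X\subset A$ be smooth with ample normal bundle, trivial stabilizer and $d<(g-1)/2$. If $X$ is not symmetric up to translation, not a product and not a symmetric power of a curve, then $G_X$ is the special linear group by \cite{JKLM, KLM}. The monodromy group then contains $\SL(V_{\chi,\iota}(X))$ for every $\iota$.

We make no claim about the excluded characters. They include the trivial one, so the conjecture for untwisted cohomology remains open.

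The proof of theorem~\ref{D} runs as follows. If the conclusion fails, a certain space $T$ of tensors on $\Lie G$ has a Galois quotient of rank one for every $\iota$. Choose a prime $p$ not dividing the order of $\chi$; this choice is the source of the term $\omega(n)$. The quotient has one Hodge weight for each $p$-adic embedding of its field of definition, and by purity these weights have average zero. The crystalline Frobenius permutes the embeddings, and in doing so moves the reduction of $x_\chi$ along its orbit under the Verschiebung.

The key point is proposition~\ref{chains}. Along a piece of an orbit that starts outside a certain divisor of degree $p^{O(1)}$, all but a bounded number of the weights are positive. This holds because the $\cD$-module attached to $T$ is generated by its Hodge pieces of positive weight, and because the Fourier--Mukai transform turns iteration of the Verschiebung into Serre vanishing. Hence a positive proportion of the conjugates of $x_\chi$ reduce into that divisor. Isogeny estimates then produce a small endomorphism that kills $x_\chi$.

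\subsection{Comparison with previous approaches}
Convolution groups were known to control the geometric monodromy of twisted cohomology when the variety moves \cite{LS, JKLM, Liu25}. Combined with Hilbert irreducibility or with \cite{CT12}, this gives large Galois images for most members of a family, but says nothing about a prescribed member. Over finite fields, convolution groups govern the distribution of Frobenius classes on average over all characters \cite{Kat12, FFK}. Such averages do not give finiteness of the exceptional set.

Several ideas below are borrowed. The use of purity to balance Hodge weights is from Lawrence and Venkatesh \cite{LV}. The passage from Frobenius to Verschiebung by the Fourier--Mukai transform is from the generic vanishing theory of Cartier modules \cite{HP16, Bau25}. Studying torsion points by reduction modulo $p^2$, and by intersecting translates, goes back to Raynaud \cite{Ray83} and Hindry \cite{Hin88}. Proposition~\ref{chains} is similar in spirit to Tsuzuki's minimal slope theorem \cite{Tsu23}, which we do not use.

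\subsection*{Conventions}
Pullbacks of local systems and line bundles from $A$ are denoted by the same symbol. For a variety $Y$ over $A$ we put $Y_n=Y\times_{A,[n]}A$. We write $\cP$ for the Poincar\'e bundle and $\cL_x$ for the line bundle given by $x\in B$. If $x$ has invertible finite order, $\cL_x$ carries the connection coming from the corresponding \'etale cover. The \emph{degree} of a closed subset of $B$ is the sum of the degrees of its components. The letter $c$ denotes positive constants that may change from line to line. They depend on the fixed geometric data, and never on $\chi$, $\ell$ or $p$.

\section{The convolution group}\label{sec:group}

We first describe the convolution group in a way that makes sense in every cohomology theory. Let $f\colon Y\to A$ be a morphism, with $Y$ smooth and projective of pure dimension $d$.

\subsection{Tannaka formalism}
Let $P$ be the direct sum of the perverse cohomology sheaves of $Rf_*\bbC_Y$. It is semisimple by the decomposition theorem. Call a torsion character $\chi$ \emph{good} if $\rH^i(A,P\otimes L_\chi)=0$ for all $i\ne0$. By generic vanishing \cite{KW, Sch15}, general characters are good. If $\chi$ is good of order $n$, so are its conjugates $\chi^a$ for $a\in(\bbZ/n)^\times$. For good $\chi$ put
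\[ V_\chi=\rH^*(Y(\bbC),L_\chi),\qquad\text{so that}\qquad V_\chi\otimes\bbC=\rH^0(A,P\otimes L_\chi). \]

A perverse sheaf is \emph{negligible} if its Euler characteristic is zero. Modulo negligible sheaves, $P$ generates a semisimple Tannakian category under convolution, and $\rH^0(A,-\otimes L_\chi)$ is a fiber functor for every good $\chi$ \cite{KW}. By the K\"unneth formula, the simple constituents of iterated convolutions of $P$ and its dual have no twisted cohomology outside degree zero.

Let $G(P)$ be the Tannaka group and $G$ the derived group of its identity component. We use the following theorem of Weissauer \cite{Wei12}; see also \cite[sect.~3]{JKLM}.
\begin{equation}\label{punctual}
\parbox{0.84\textwidth}{The quotient $G(P)/G$ is diagonalizable, and its characters are the skyscraper sheaves $\delta_a$ in the category generated by $P$.}
\end{equation}
The points $a$ that occur are algebraic, because all sheaves involved are constructible for stratifications defined over $\Qb$.

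\subsection{Vertical classes}\label{sec:vertical}
Up to a Tate twist, Poincar\'e duality and the K\"unneth formula give
\[ V_\chi^{\otimes i}\otimes (V_\chi^\vee)^{\otimes j}\;=\;\rH^*(Y^{i+j},L_\chi), \]
where $Y^{i+j}$ maps to $A$ by the sum of $i$ copies of $f$ and $j$ copies of $-f$. Call a class in this space \emph{vertical} if it is supported on finitely many fibers of this map.

\begin{lemma}\label{vertical}
For good $\chi$, the $G$-invariant tensors are the vertical classes.
\end{lemma}

\begin{proof}
Write the direct image of the constant sheaf of $Y^{i+j}$ as $\bigoplus Q_m[-m]$ with $Q_m$ perverse. Only $Q_m$ contributes to twisted cohomology in degree $m$. So the classes of degree $m$ supported over $a\in A$ form the image of
\[ \Hom(\delta_a,Q_m\otimes L_\chi)=\rH^0_{\{a\}}(A,Q_m\otimes L_\chi)\too\rH^0(A,Q_m\otimes L_\chi). \]
This is the contribution of the summands $\delta_a$, and we conclude by \eqref{punctual}.
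\end{proof}

Since $G$ is reductive, it is the group fixing all vertical classes. These classes are the Gysin images from resolutions of fibers \cite[8.2.8]{Del74}. Hence $G$ is defined over $\Qb$, and it is normalized by the Galois action and by the Hodge cocharacter. The same recipe defines a group in de Rham cohomology. The Betti and $p$-adic comparison isomorphisms \cite{Fal89} identify all these groups, since they respect pullbacks, K\"unneth maps and Poincar\'e duality.

\subsection{Adjoint tensors}\label{sec:tensors}
Assume $\frg=\Lie G$ is nonzero and put $s=\dim\frg$. Let
\[ T\;\subset\;\frg^{\otimes s}\;\subset\;\End(V_\chi)^{\otimes s} \]
be the sum of the nontrivial irreducible subrepresentations of $\frg^{\otimes s}$. Let $e$ be the orthogonal projection onto $T$ for the trace form. It commutes with the normalizer of $G$ and is compatible with the comparison isomorphisms. Put $w=ds$ and
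\[ h\colon Z=(Y\times Y)^s\too A,\qquad (y_i,y_i')_i\longmapsto\textstyle\sum_i\,(f(y_i)-f(y_i')). \]
As $G$ preserves the cohomological degree, we may regard $e$ as an endomorphism of the middle cohomology $\rH^{2w}(Z,L_\chi)(w)$, which is pure of weight zero.

\begin{lemma}\label{hyperplane}
Over an algebraically closed field of characteristic zero, every proper connected subgroup of $G^\ad$ stabilizes a hyperplane in $T$.
\end{lemma}

\begin{proof}
Let $\frh$ be its Lie algebra. If $\frh$ is not an ideal, the line $\det\frh\subset\frg^{\otimes\dim\frh}$ is stable under $\frh$ and not under $\frg$. If $\frh$ is an ideal, any line in the complementary ideal has this property. The transpose of the Lie bracket embeds $\frg$ in $\frg^{\otimes2}$, so there is such a line in $\frg^{\otimes s}$. Its projection to $T$ is a stable line, and $T$ is self-dual.
\end{proof}

\section{Proof of theorems \ref{A}, \ref{B} and \ref{C}}

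Here we take theorem~\ref{D} for granted and derive the other results of the introduction. The main point is to pass from one embedding $\iota$ to all of them.

\subsection{Independence of $\ell$}
The next lemma is an instance of a theorem of Hui \cite{Hui13}. We recall the argument.

\begin{lemma}\label{rank}
The semisimple rank of the connected monodromy group of the semisimplification of $V_{\chi,\iota}(X)$ does not depend on $\iota$.
\end{lemma}

\begin{proof}
Let $W$ and $W'$ be the semisimplifications for $\iota$ and $\iota'$, restricted to a number field over which both monodromy groups are connected. At almost all places they have the same algebraic Frobenius polynomials. This follows from Gabber's theorem \cite{Fuj02}, applied to the twists of the reductions of $X_n$ by deck transformations, where $n$ is the order of $\chi$. The rank of a monodromy group is the dimension of the Zariski closure of the set of Frobenius polynomials. So $W$ and $W'$ have monodromy groups of the same rank.

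Let $z$ and $z'$ be the dimensions of the centers. Let $\eta$ be the direct sum of a basis of the characters of the monodromy group of $W$. These Galois characters are de Rham, so they come from algebraic Hecke characters \cite[ch.~III]{Ser68}. Thus $\eta$ has a companion $\eta'$ for $\iota'$, whose monodromy group again has dimension $z$. Adding $\eta$ to $W$ does not change the rank, hence neither does adding $\eta'$ to $W'$. The connected monodromy groups of $W'\oplus\eta'$ and $W'$ are therefore isogenous, which gives $z'\ge z$. By symmetry $z=z'$.
\end{proof}

\subsection{Proof of theorem~\ref{A} and of the corollary}
Let $Y\to X$ be a resolution, and let $P_X$ be the direct image of $\IC_X$ on $A$. It is the sum of the constituents of $P$ with $d$-dimensional support. Hence for good $\chi$ the subspace
\[ W=V_{\chi,\iota}(X)\;\subset\; V_\chi\otimes_\iota\Qb_\ell \]
is stable under $G$ and under the Galois action.

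By \eqref{punctual}, the algebra $\End_G(W)$ is spanned by maps induced by morphisms from $P_X$ to its translates by algebraic points. All these sheaves are intermediate extensions of local systems with finite arithmetic monodromy. So each such morphism is defined over a number field, as is the identification of $L_\chi$ with its translate. It follows that $H_{\chi,\iota}$ commutes with $\End_G(W)$. Moreover $H_{\chi,\iota}$ is connected, so it acts on $G$ by inner automorphisms. Its image $H$ in $\GL(W)$ thus satisfies
\[ H\;\subset\;G_X\cdot S, \]
where $S$ is the torus of units of the center of $\End_G(W)$.

Let $\chi$ be general. For the embedding given by theorem~\ref{D}, the derived group of $H$ is $G_X$. By lemma~\ref{rank}, for every $\iota$ a Levi subgroup of $H$ then has semisimple rank equal to the rank of $G_X$. If $H$ were not reductive, it would lie in a proper parabolic subgroup of $G_X\cdot S$ by the Borel--Tits theorem, and this semisimple rank would be smaller. So $H$ is reductive and $W$ is semisimple. Finally, a semisimple group with only factors of type $\mathrm A$ has no proper connected semisimple subgroup of maximal rank. \qed

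\subsection{Proof of theorem~\ref{B}}
Choose $m$ such that $\chi^m=1$ for the finitely many characters excluded in the corollary. Over $\Qb_\ell$ and on an open subgroup, the cokernel is the sum of the $V_{\chi,\iota}(X)$ with $\chi^n=1$ and $\chi^m\neq1$. Hence it is semisimple.

Since $X$ is smooth with trivial stabilizer, $V_{\chi,\iota}(X)$ is a minuscule representation of $G_X$ \cite[cor.~1.10]{Kra22}. It is nontrivial by \eqref{punctual}, so zero is not a weight. The connected monodromy group contains a maximal torus of $G_X$ in its derived group, and therefore stabilizes no line. So these summands contain no Tate classes. \qed

\subsection{Proof of theorem~\ref{C}}
A negligible simple perverse sheaf is invariant under a nonzero abelian subvariety \cite{Sch15}. So $\IC_X$ and $\IC_{X'}$ are not negligible, and both representations are nonzero. By purity we may assume $\dim X=\dim X'$. Apply the corollary to $X\sqcup X'$. If the two representations are isomorphic on an open subgroup, they have the same weights for a maximal torus of the convolution group, so they are isomorphic as representations of that group. By \eqref{punctual} we get $\IC_{X'}\simeq\delta_a*\IC_X$ for some $a$, that is, $X'=X+a$. \qed

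\section{The Hodge module of adjoint tensors}\label{sec:hodge}

The rest of the paper proves theorem~\ref{D}. We may assume $\frg\neq0$, and we may replace $K$ by a finite extension. In this section we realize $T$ by a filtered $\cD$-module, in a form that can be reduced modulo $p$.

\subsection{The Fourier--Mukai transform}
Over any field, for a bounded complex $E$ with coherent cohomology on $A$, put
\[ \FM(E)=R\pr_{B*}(\pr_A^*E\otimes\cP),\qquad \Phi(E)=R\mathcal{H}om(\FM(E),\cO_B). \]
The derived fiber of $\Phi(E)$ at $x$ is dual to $R\Gamma(A,E\otimes\cL_x)$. Following Pareschi and Popa, call $E$ \emph{M-regular} if for every $i>0$ the set of $x\in B$ with $\rH^i(A,E\otimes\cL_x)\ne0$ has codimension $>i$.

\begin{lemma}\label{Mreg}
If $E$ is M-regular, then $\Phi(E)$ has no cohomology in negative degrees and $\cH^0\Phi(E)$ is torsion-free. If moreover $E$ is a nonzero sheaf, then $\cH^0\Phi(E)$ has positive rank.
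\end{lemma}

\begin{proof}
Consider the spectral sequence $\mathcal{E}xt^a(\cH^b\FM(E),\cO_B)\Rightarrow\cH^{a-b}\Phi(E)$. For $b>0$ its terms with $a\le b$ vanish by the codimension bound. So the only term in total degree $\le0$ is the dual of $\cH^0\FM(E)$, and $\cH^0\Phi(E)$ is a subsheaf of it. If $E$ is a sheaf, the fibers of $\Phi(E)$ sit in degrees $\le0$, so $\Phi(E)=\cH^0\Phi(E)$. This is nonzero because $\FM$ is an equivalence \cite{Muk81}.
\end{proof}

\subsection{Construction}
We use right $\cD$-modules, whose de Rham complexes sit in degrees $[-g,0]$. Filtrations on de Rham complexes are decreasing and are normalized so that, for the filtered direct image $h_+$,
\[ \Fil^j\DR(h_+\omega_Z)=Rh_*\Omega_Z^{\ge w+j}[2w]. \]

\begin{proposition}\label{module}
There are a coherent filtered $\cD$-module $\cM$ on $A_{\Qb}$ and morphisms $\alpha\colon\cM\to h_+\omega_Z$ and $\beta\colon h_+\omega_Z\to\cM$ in the filtered derived category, with $\beta\alpha=1$, such that $C=\DR(\cM)$ has the following properties.
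\begin{enumerate}
\item For every good $\chi$, the map $\alpha\beta$ induces $e$ on $\rH^{2w}_\dR(Z,\cL_{x_\chi})$.
\item Each $C^j=\gr^jC$ is M-regular, and for generic $x$ the cohomology of $C^j\otimes\cL_x$ sits in degree zero.
\item The degree zero term $\cS\subset\cM$ of $\Fil^1C$ generates $\cM$ as a $\cD$-module.
\end{enumerate}
\end{proposition}

\begin{proof}
We work over $\bbC$ and descend at the end.

(1) By Saito's theory \cite{Sai88}, the perverse sheaf $Q={}^p\cH^{2w}(Rh_*\bbC)$ underlies a self-dual polarizable Hodge module whose filtered $\cD$-module is a direct summand of $h_+\omega_Z$. As a Hodge module with complex coefficients \cite{PPS17}, the non-negligible part of $Q$ is $\bigoplus H_\lambda\otimes Q_\lambda$. Here the $H_\lambda$ are Hodge structures, and the $Q_\lambda$ are simple and pairwise nonisomorphic as perverse sheaves.

The projector $e$ commutes with $G(P)$, so it comes from an endomorphism $\bigoplus e_\lambda\otimes1$ of $Q$. This endomorphism does not depend on $\chi$, because any two fiber functors are isomorphic. Since $e$ respects the Hodge decomposition, so does each $e_\lambda$. Its image gives $\cM$, $\alpha$ and $\beta$. Thus $\cM$ is a direct sum of simple filtered modules, none of which is negligible or supported at a point.

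(2) Let $\cM'$ be any non-negligible simple summand of the Hodge module $Q$, with perverse sheaf $Q'$. Each $\cL_x$ comes from a unitary character $\xi$. The Hodge--de Rham spectral sequence of $Z$ with coefficients in $L_\xi$ degenerates, hence
\[ \rH^i(A,Q'\otimes L_\xi)\;\simeq\;\textstyle\bigoplus_j\rH^i(A,\gr^j\DR(\cM')\otimes\cL_x). \]
Let $i\neq0$. By \cite{Sch15}, each component of the locus of characters where the left side is nonzero is a translate $\xi_0\cdot\Hom(\pi_1(A/A'),\bbC^\times)$, for a nonzero abelian subvariety $A'$. By generic vanishing on $A/A'$, the direct image of $Q'\otimes L_{\xi_0}$ on $A/A'$ has nonzero perverse cohomology in degree $i$. Hence $|i|\le\dim A'$. Equality would make $Q'\otimes L_{\xi_0}$ a pullback from $A/A'$ \cite[4.2.4--4.2.6]{BBD}, hence negligible. So the corresponding locus in $B$ has codimension $>|i|$.

(3) Let $\cM'$ be a simple summand of $\cM$. Let $j_0$ and $j_1$ be the smallest and largest $j$ for which $\gr^j\DR(\cM')$ is not acyclic. Looking at the generic point of the support shows that $j_1-j_0$ is at least the dimension of the support. So $j_0<j_1$.

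The complex $\gr^{j_1}\DR(\cM')$ is a sheaf, namely the first nonzero step of the filtration of $\cM'$. By lemma~\ref{Mreg}, $j_1$ is a Hodge weight of the subrepresentation $T'\subset T$ given by $\cM'$. Duality of Hodge modules exchanges $\gr^j\DR$ with the Grothendieck dual of $\gr^{-j}\DR$ \cite[2.4]{Sai88}, so the same argument for the dual of $\cM'$ shows that $j_0$ is a Hodge weight of $T'$.

The Hodge cocharacter normalizes $G$, so it acts on $T$ through $G^\ad$. Its weights on $T'$ therefore sum to zero, and $j_1\ge1$. Thus $\cS\cap\cM'$ is nonzero, and it generates the simple module $\cM'$.

It remains to descend. The triple $(\cM,\alpha,\beta)$ is defined over a finitely generated $\Qb$-algebra $R\subset\bbC$. For each good $\chi$, the map $\alpha\beta$ acts on $\rH^{2w}_\dR(Z_{\Qb},\cL_{x_\chi})\otimes R$ as $e\otimes1$, because it does so over $\bbC$. So (1) survives specialization. Properties (2) and (3) hold on a dense open subset of $\operatorname{Spec}R$, and we specialize at a closed point of it.
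\end{proof}

\subsection{Integral models}\label{sec:models}
Enlarge $K$ so that these data and all endomorphisms of $B$ are defined over it. By \cite{Ser13}, after a further extension the image of $\Gamma=\Gal(\Qb/K)$ in $\prod_\ell\GL(T_\ell B)$ is the product of its projections.

Now spread everything out over $\cO_K[1/N]$, using the ring of crystalline differential operators $\cD=\cO_A\otimes\Sym\Lie A$. This is possible because coherent filtered modules are graded coherent modules over the Rees ring, which is Noetherian. The functors $h_+$ and $\DR$ are given by Spencer complexes, so they make sense over any base and commute with base change. For $N$ divisible enough we have:
\begin{itemize}
\item $A$, $B$ and $Z$ are smooth and projective, and $\Theta$ gives a polarization $\lambda\colon B\to A$ of invertible degree.
\item Properties (2) and (3) of proposition~\ref{module} hold on every fiber.
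\item The sheaves $\cS$, $R^bh_*\Omega^a_Z$ and $\cE^j=\cH^0\Phi(C^j)$ commute with passage to fibers. On each fiber $\cE^j$ embeds in a sum of copies of $\Theta^{a_0}$, for a fixed $a_0\ge1$.
\item There is an open $U\subset B$, the complement of a relative divisor, over which $\Phi(C^j)=\cE^j$ and $\cE^j\otimes\Theta^{a_0}$ is trivialized by sections defined on all of $B$.
\item All sheaves $R^b\pr_{B*}(\Omega_Z^a\otimes\cP)$ are locally free over $U$.
\end{itemize}
The ranks of the $\cE^j$ add up to $\rho=\dim T$, and $C^j=0$ for $|j|>w$.

\section{Frobenius chains}\label{sec:chains}

This section contains the main estimate. Let $p$ be a large prime that splits completely in $K$, and let $v$ be a place above it. All schemes are now reduced at $v$ and extended to $\bbF=\bar\bbF_p$. Let $F$ be their $\bbF$-linear Frobenius endomorphism. Let $\nu\colon B\to B$ be the Verschiebung, so that $F^*\cL_x=\cL_{\nu x}$. Then
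\[ \Phi(F_*E)=\nu^*\Phi(E), \]
and $\nu^*\Theta$ is numerically equivalent to $\Theta^p$.

\subsection{Divided Frobenius}\label{sec:divided}
For $p>2w+1$, the divided crystalline Frobenius maps give an $\cO_Z$-linear isomorphism in the derived category
\begin{equation}\label{DI}
\bar\varphi\colon\quad\textstyle\bigoplus_a\Omega_Z^a[-a]\;\stackrel{\sim}{\too}\;F_*\Omega_Z^\bullet;
\end{equation}
see \cite[II.2]{FM87}, \cite[II.2]{Kat87} and compare \cite{DI87}.

We recall why it is linear. Embed the model of $Z$ over $\bbZ_p$ in a projective space with its standard Frobenius lift, and take the de Rham complex of the divided power envelope. On the $a$-th step of its Hodge filtration the Frobenius is divisible by $p^a$. Modulo $p$, the divided map kills the next step and is $p$-linear over functions, which gives \eqref{DI}. Finite \'etale covers of $Z$ extend uniquely to the envelope. So for $x$ of order prime to $p$, the divided Frobenius maps with coefficients in $\cL_x$ reduce to $\bar\varphi\otimes\cL_x$.

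Put $\cC=F_*C$. This is a filtered complex of $\cO_A$-modules with graded pieces $F_*C^j$, and a direct summand of $Rh_*F_*\Omega_Z^\bullet[2w]$. Composing $\alpha$, the inverse of $\bar\varphi$, the projection to the summand $a=w+j$, and $\gr^j\beta$, we obtain morphisms
\[ \kappa_j\colon\cC\too C^j. \]
For $x\in B(\bbF)$ put $E(x)=\rH^0(A,\cC\otimes\cL_x)$ and $E^j(x)=\rH^0(A,C^j\otimes\cL_x)$. If $\nu x\in U$, then $E(x)$ is filtered with $\gr^jE(x)=E^j(\nu x)$.

\begin{definition}
Let $x,\nu x,\dots,\nu^rx\in U(\bbF)$. A \emph{chain of length $r$ at $x$} consists of integers $k_0,\dots,k_r\in[-w,w]$, its \emph{weights}, and nonzero linear forms $q_i$ on $E^{k_i}(\nu^ix)$, subject to the following condition. For $i<r$, the form $q_i\circ\kappa_{k_i}$ on $E(\nu^ix)$ vanishes on $\Fil^{k_{i+1}+1}$ and induces $q_{i+1}$ on $\gr^{k_{i+1}}$.
\end{definition}

\begin{proposition}\label{chains}
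Let $r=(w+1)(2\rho+2)$. For all large $p$ there is a closed subset $D_v\subsetneq B$ of degree $\le p^c$, containing $\nu^{-i}(B\smallsetminus U)$ for $0\le i\le r$, such that every chain of length $r$ at a point outside $D_v$ satisfies
\[ k_0+\dots+k_r\;\ge\;1. \]
\end{proposition}

\subsection{A vanishing lemma}
Put $\cF=\cH^0\Phi(\cC)$ and $\cF^j=\cH^0\Phi(\cC/\Fil^{j+1})$. Since $\nu$ is flat, the first assertion of lemma~\ref{Mreg} holds for each $F_*C^j$, and hence for all steps and quotients of the filtration of $\cC$. Therefore $\cF$ is torsion-free, the $\cF^j$ form an increasing filtration by saturated subsheaves, and we have exact sequences
\begin{equation}\label{exact}
0\too\cF^{j-1}\too\cF^j\too\nu^*\cE^j.
\end{equation}
If $\nu x\in U$, the fiber of $\cF^j$ at $x$ is the space of linear forms on $E(x)$ that vanish on $\Fil^{j+1}$.

\begin{lemma}\label{vanishing}
There is a constant $c_0$ such that for all large $p$ and all $a\ge1$ and $i$ with $p^i\ge c_0a$, we have $\rH^0(B,\nu^{i*}\cF^0\otimes\Theta^a)=0$.
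\end{lemma}

\begin{proof}
Replacing $a$ by $a+1$ if necessary, we may assume $p\nmid a$. Consider the vector bundle
\[ \cN=F^{i*}R^g\pr_{A*}(\cP\otimes\Theta^{-a}) \]
on $A$. Serre duality and the projection formula give
\[ \rH^0(B,\nu^{i*}\Phi(E)\otimes\Theta^a)=\rH^0(A,E\otimes\cN)^\vee, \]
naturally in $E$. So the sections in question embed in the space of linear forms on $\rH^0(A,\cC\otimes\cN)$ that vanish on the image of $\rH^0(A,\Fil^1\cC\otimes\cN)$. It suffices to show that the map
\begin{equation}\label{onto}
\rH^0(A,F_*\cS\otimes\cN)\too\rH^0(A,\cC\otimes\cN)
\end{equation}
is surjective.

\emph{Step 1: uniform Serre vanishing.} Fix a very ample $\cO(1)$ on the model of $A$. By \cite[3.11]{Muk81}, the pullback of $\cN$ under the isogeny $a\lambda\colon B\to A$ is a sum of copies of $\Theta^{ap^i}$. The pullback of $\cO(b)$ is numerically $a^2b\,\lambda^*\cO(1)$. Hence for $b$ bounded and $p^i/a$ large, $\cN(-b)$ pulls back to a sum of ample line bundles. The isogeny has degree prime to $p$, so $\cN(-b)$ has no higher cohomology.

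Sheaves in a bounded family on the fibers of $A$ have resolutions whose first $g$ terms are sums of bundles $\cO(-b)$ with $b$ bounded. So for $c_0$ large in terms of the family, their tensor products with $\cN$ have no higher cohomology.

\emph{Step 2: generation.} By \eqref{DI}, the cohomology sheaves of $\cC$ are direct summands of the reductions of fixed sheaves. Step 1 thus identifies the target of \eqref{onto} with $\rH^0(A,\cH\otimes\cN)$, where
\[ \cH=\cH^0(\cC)=F_*(\cM/\cM\cdot\Lie A). \]
The map $F_*\cS\to\cH$ is surjective because $\cS$ generates $\cM$.

Write $\cH\oplus\cH'=\bigoplus_mR^{2w-m}h_*\Omega^m_Z$. Fix $b>g$, independent of $p$, such that this sum twisted by $\cO(b)$ is globally generated. For large $p$ the sheaf $(F_*\cS)(b)$ is $0$-regular, since $\rH^m(A,\cS(p(b-m)))=0$ for $1\le m\le g$. So the image $\Sigma$ of its global sections generates $\cH(b)$, and we get a surjection
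\[ \bigl(\Sigma\oplus\rH^0(A,\cH'(b))\bigr)\otimes\cO(-b)\too\cH\oplus\cH'. \]
Surjections of this shape are parametrized by open subsets of finitely many Grassmannians over $\cO_K[1/N]$, so their kernels form a bounded family. By step 1, the map $\Sigma\otimes\rH^0(A,\cN(-b))\to\rH^0(A,\cH\otimes\cN)$ is surjective. Hence so is \eqref{onto}.
\end{proof}

\subsection{Proof of proposition~\ref{chains}}
The number of weight sequences is bounded, so we may fix $k_0,\dots,k_r$. We start with $D_v=\bigcup_{i\le r}\nu^{-i}(B\smallsetminus U)$ and enlarge it as we go.

\emph{Step 1: chains at the generic point.} We define subspaces $N_0\supset\dots\supset N_r$ of the generic fiber of $\cE^{k_0}$, and linear maps $\Psi_i$ from $N_i$ to the generic fiber of $\nu^{i*}\cE^{k_i}$. Let $N_0$ be the whole fiber and $\Psi_0$ the identity. Put
\[ N_{i+1}=\{u\in N_i\mid\kappa_{k_i}^*\Psi_i(u)\in\nu^{i*}\cF^{k_{i+1}}\}, \]
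and let $\Psi_{i+1}(u)$ be the image of $\kappa_{k_i}^*\Psi_i(u)$ under \eqref{exact}.

Let $u$ be a global section of $\cE^{k_0}\otimes\Theta^a$ that lies generically in $N_i$. Since the $\cF^j$ are saturated, all sections occurring in the definition of $\Psi_i(u)$ are regular on the whole of $B$. Moreover, if $u(x)=q_0$ for a chain at $x$ with our weights, then $\Psi_i(u)(x)=q_i$.

\emph{Step 2: bases of small degree.} We construct global sections $u_1,\dots,u_m$ of $\cE^{k_0}\otimes\Theta^a$ which form a basis of $N_i$, with $a\le c_1p^i$ for a constant $c_1$, such that
\begin{equation}\label{span}
q_0\in\langle u_1(x),\dots,u_m(x)\rangle\quad\text{for every chain with our weights at any }x\notin D_v.
\end{equation}
For $i=0$ take the trivializing sections of section~\ref{sec:models}.

To pass from $N_i$ to $N_{i+1}$, we require for $j=w,w-1,\dots,k_{i+1}+1$ in turn that the image of $\kappa_{k_i}^*\Psi_i(u)$ in $\nu^{(i+1)*}\cE^j$ vanishes. This sheaf embeds in a sum of copies of $\Theta^b$ with $b=a_0p^{i+1}+1$, and we treat the coordinates one at a time. A coordinate sends the current basis $u_1,\dots,u_m$ to sections $b_1,\dots,b_m$ of $\Theta^{a+b}$. If all of them vanish, we do nothing. Otherwise, say $b_1\neq0$. We add its zero divisor to $D_v$ and take as the new basis
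\[ b_1u_l-b_lu_1\;\in\;\rH^0(B,\cE^{k_0}\otimes\Theta^{2a+b}),\qquad l=2,\dots,m. \]

Suppose $q_0=\sum t_lu_l(x)$. The chain condition gives $\sum t_lb_l(x)=0$, hence
\[ \textstyle\sum_{l\ge2}t_l\,(b_1u_l-b_lu_1)(x)=b_1(x)\,q_0. \]
So \eqref{span} is preserved. Each change of basis lowers the dimension, so there are at most $\rho$ changes in all. This gives $a\le c_1p^i$ and $\deg D_v\le cp^r$.

\emph{Step 3: counting.} Let $p\ge c_0c_1$ and consider a chain at $x\notin D_v$. Suppose $N_i=N_{i+2}$. By step 2 there is a section $u$ of $\cE^{k_0}\otimes\Theta^a$, lying generically in $N_{i+2}$, with $a\le c_1p^i$ and $u(x)=q_0$. Then
\[ \kappa_{k_{i+1}}^*\Psi_{i+1}(u)\;\in\;\rH^0(B,\nu^{(i+1)*}\cF^{k_{i+2}}\otimes\Theta^a). \]
This section is nonzero, because it induces $q_{i+2}$ at $x$. Since $p^{i+1}\ge c_0a$, lemma~\ref{vanishing} forces $k_{i+2}\ge1$.

There are at most $2\rho$ indices $i$ with $N_i\ne N_{i+2}$. So at most $2\rho+2$ of the weights are $\le0$, and the sum of all weights is at least $r+1-(w+1)(2\rho+2)=1$. \qed

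\section{Galois orbits of torsion points modulo $p$}\label{sec:torsion}

We now show that the conjugates of a general torsion point cannot accumulate on a divisor of small degree modulo $p$. The difficulty is that the reduction of $B$ may have abelian subvarieties that do not lift. Proportions in $\Gamma$ are taken for the Haar measure.

\begin{proposition}\label{orbits}
Fix a place of $\Qb$ above a prime $p\nmid N$, with reduction $B_\bbF$. Let $x\in B(\Qb)$ have order $n$ prime to $p$, and let $t\ge2+\omega(n)$ be an integer. Let $D\subsetneq B_\bbF$ be closed of degree $\le t$. Suppose that $a\gamma x$ reduces into $D$ for a proportion $\ge1/t$ of the pairs $(a,\gamma)\in(\bbZ/n)^\times\times\Gamma$. Then $\psi(x)=0$ for some nonzero $\psi\in\End(B)$ with $\|\psi\|\le t^c$.
\end{proposition}

\subsection{Three lemmas}

\begin{lemma}\label{translates}
Let a group act on a projective variety by automorphisms that preserve degrees, and let $\Omega$ be a finite orbit. Let $t\ge2$ be an integer, and let $W$ be an irreducible subvariety of degree $\le t$ containing a proportion $\ge1/t$ of $\Omega$. Put $t'=t^{5^{\dim W}}$. Then $W$ contains an irreducible subvariety of degree $\le t'$ that meets $\Omega$ and has fewer than $2t'$ translates. The same holds for linear actions and linear subspaces.
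\end{lemma}

\begin{proof}
If $W$ has fewer than $2t$ translates we are done. Otherwise, by inclusion-exclusion, two among $2t$ distinct translates share a proportion $\ge1/(2t^2)$ of $\Omega$. We may assume that one of them is $W$. By B\'ezout's inequality, their intersection has a component of degree $\le t^2$ that contains a proportion $\ge1/(2t^4)\ge t^{-5}$ of $\Omega$. We conclude by induction on the dimension.
\end{proof}

\begin{lemma}\label{isogeny}
Let $L/K$ be finite and let $W\subset B[n]$ be a subgroup stable under $\Gal(\Qb/L)$. There are $\epsilon\in\End(B)$ and a positive integer $M\le(2[L:K])^c$ with
\[ MW\;\subset\;\epsilon B[n]\;\subset\;W. \]
\end{lemma}

\begin{proof}
Factor $[n]$ as $B\to B/W\stackrel{\pi}{\to}B$. Then $\pi$ maps $(B/W)[n]$ onto $W$. The isogeny theorem of Masser and W\"ustholz \cite{MW95}, in the form \cite[th.~1.4]{GR14}, gives an isogeny $\pi'\colon B\to B/W$ of degree $M\le(2[L:K])^c$. Take $\epsilon=\pi\pi'$.
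\end{proof}

The last lemma is proved in appendix~\ref{app}.

\begin{lemma}\label{spread}
There is a constant $\theta>0$ with the following property. Let $x\in B[n]$, let $u$ be a homomorphism from $B[n]$ to an abelian group, and let $m$ be the exponent of $u(\bbZ[\Gamma]x)$. Then the proportion of $\gamma\in\Gamma$ with $u(\gamma x)=0$ is at most $cm^{-\theta}$.
\end{lemma}

\subsection{Proof of proposition~\ref{orbits}}
We identify $B[n]$ with its reduction.

\emph{Step 1: an endomorphism modulo $p$.} The units form a proportion $\ge1/t$ of $\bbZ/n$. So for a proportion $\ge1/(2t)$ of all $\gamma$, the set $D$ contains a proportion $\ge1/(2t^2)$ of the cyclic group generated by $\gamma x$. Fix such a $\gamma$ and apply lemma~\ref{translates} to a component of $D$ and to translations by this group. We find an irreducible $W\subset D$ of degree $\le t^c$ whose stabilizer contains a subgroup of index $\le t^c$ of the cyclic group.

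The stabilizer is an intersection of translates of $W$. It is therefore cut out by forms of degree $\le\deg W$, and has degree $\le t^c$. So its reduced identity component $B'\subsetneq B_\bbF$ has degree $\le t^c$, and $m\gamma x\in B'$ for some $1\le m\le t^c$.

Let $\epsilon'$ be the symmetric idempotent of $\End(B_\bbF)\otimes\bbQ$ with image $B'$. It becomes integral after multiplication by the degree $m'\le t^c$ of the polarization induced on $B'$. Then $u=mm'(1-\epsilon')\in\End(B_\bbF)$ satisfies
\[ u(\gamma x)=0,\qquad\tr(u)>0,\qquad\|u\|\le t^c. \]
The lattice $\End(B_\bbF)$ has rank $\le4g^2$, and its trace form has denominators bounded in terms of $\deg\lambda$. So it has at most $t^c$ such elements, and a single $u$ works for a proportion $\ge t^{-c}$ of all $\gamma$. By lemma~\ref{spread}, after multiplying $u$ by a positive integer $\le t^c$ we may assume that $u$ kills $\bbZ[\Gamma]x$.

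\emph{Step 2: lifting.} Apply lemma~\ref{isogeny} to $\bbZ[\Gamma]x$ with $L=K$. Then $u\epsilon$ kills $B[n]$, so it is divisible by $n$ in $\End(B_\bbF)$. Let
\[ \tau\colon\End(B_\bbF)\otimes\bbQ\too\End(B)\otimes\bbQ \]
be the orthogonal projection. It is right $\End(B)$-linear because its target is stable under the Rosati involution, and it preserves traces because its target contains $1$. There is an integer $\Delta\ge1$, depending only on $B$ and $\Theta$, such that $\Delta\tau$ maps $\End(B_\bbF)$ into $\End(B)$.

Hence $\Delta\tau(u)\epsilon$ is divisible by $n$ in $\End(B)$, and $\Delta\tau(u)$ kills $Mx\in\epsilon B[n]$. The endomorphism $\psi=M\Delta\tau(u)$ kills $x$ and has norm $\le t^c$. It is nonzero because its trace is positive. \qed

\section{$p$-adic Hodge theory: Proof of theorem~\ref{D}}

It remains to produce chains from a small monodromy group. Let $\chi$ be a good character of order $n$ such that $H_{\chi,\iota}\to G^\ad$ is not surjective for any $\iota$. We show that $\chi$ is not $c$-general, for a constant $c$ independent of $\chi$.

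\subsection{Hodge weights of a quotient}
Let $p$ be the least prime not dividing $nN$ that splits completely in $K$ and is large enough for section~\ref{sec:chains}. Completely split primes have positive density, so
\begin{equation}\label{smallp}
p\;\le\;(2+\omega(n))^c.
\end{equation}
Fix $\iota\colon\Qb\to\Qb_p$. The field $K(A[n],\mu_n)$ is unramified at $p$, and its Galois group acts on $V_\chi\otimes_\iota\Qb_p$ by a representation that is crystalline above $p$. Let $L$ be the extension cut out by the component group of the monodromy group. Crystalline representations with finite image are unramified, so $L$ is still unramified at $p$.

By lemma~\ref{hyperplane}, there are a character $\eta$ of $\Gal(\Qb/L)$ and an equivariant surjection
\[ q\colon\rH^{2w}(Z,L_\chi)(w)\otimes_\iota\Qb_p\too\eta\qquad\text{with}\quad q\circ e=q. \]
Choose a finite extension of $\bbQ_p$, with ring of integers $\cO$, over which $q$ is defined and which contains all conjugates of $L$. The filtered Frobenius modules of $\eta$ at the places above $p$ split into lines, one for each embedding $\sigma\colon L\to\Qb_p$. Let $k(\sigma)\in[-w,w]$ be the jump of the filtration on the line indexed by $\sigma$.

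The transfer of $\eta$ to $\Gal(\Qb/\bbQ)$ is de Rham and pure of weight zero, so it has finite order. As in \cite[sect.~2]{LV}, this gives
\begin{equation}\label{balance}
\textstyle\sum_\sigma k(\sigma)=0.
\end{equation}

\subsection{From quotients to chains}
Let $v$ be the place of $K$ given by $\sigma$. By the crystalline comparison theorem for $Z_n$, the $\sigma$-component of the filtered module of the source of $q$ is $\rH^{2w}_\dR(Z,\cL_{x(\sigma)})$. Here $Z$ is taken over $\cO[1/p]$ via $v$, and
\[ x(\sigma)=\sigma(a\,x_\chi),\qquad\text{where $a\in(\bbZ/n)^\times$ satisfies $\iota(\zeta)=\sigma(\zeta)^a$ for $\zeta\in\mu_n$.} \]
The Frobenius $\varphi$ maps the component $\sigma$ to a component $\sigma'$ above the same place $v$. The map $\sigma\mapsto\sigma'$ is a permutation, and the reductions satisfy $\bar x(\sigma')=\nu\bar x(\sigma)$. Write $\sigma_0=\sigma$ and $\sigma_{i+1}=\sigma_i'$.

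\begin{lemma}\label{tochains}
If $\bar x(\sigma)\notin D_v$, there is a chain at $\bar x(\sigma)$ with weights $k(\sigma_0),\dots,k(\sigma_r)$.
\end{lemma}

\begin{proof}
For any embedding $\sigma$, let $\Lambda_\sigma$ and $\Fil^j\Lambda_\sigma$ be the images in the $\sigma$-component of integral de Rham cohomology and of its Hodge filtration. Put $\varphi_j=p^{-j}\varphi$, with the Tate twist taken into account. The de Rham cohomology of $Z_n$ over $\bbZ_p$ is a Fontaine--Laffaille module \cite[II.2]{FM87}, hence
\begin{equation}\label{FL}
\Lambda_{\sigma'}=\textstyle\sum_j\varphi_j(\Fil^j\Lambda_\sigma).
\end{equation}
The map $q$ induces linear forms $q_\sigma$, which we scale so that $q_\sigma(\Lambda_\sigma)=\cO$. The form $q_\sigma$ vanishes on $\Fil^{k(\sigma)+1}$, and
\[ q_{\sigma'}\circ\varphi=c_\sigma q_\sigma \]
for a nonzero scalar $c_\sigma$.

Applying $q_{\sigma'}$ to \eqref{FL} shows that $c_\sigma$ has $p$-adic valuation at most $k(\sigma)$. By weak admissibility of the filtered modules of $\eta$, the valuations of the $c_\sigma$ and the integers $k(\sigma)$ have the same sum. So $p^{-k(\sigma)}c_\sigma$ is a unit for every $\sigma$. Modulo the maximal ideal of $\cO$, we obtain on $\Fil^j\Lambda_\sigma$
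\begin{equation}\label{relation}
\bar q_{\sigma'}\circ\varphi_j=
\begin{cases}
\text{a nonzero multiple of }\bar q_\sigma&\text{if }j=k(\sigma),\\
0&\text{otherwise.}
\end{cases}
\end{equation}
By \eqref{FL}, the form induced by $\bar q_\sigma$ on $\gr^{k(\sigma)}$ is nonzero.

Now assume $\bar x(\sigma)\notin D_v$, so that $\bar x(\sigma_i)\in U$ for $i\le r$. At these points Hodge cohomology over $\cO$ is free in all degrees. The Hodge--de Rham spectral sequence therefore degenerates integrally, and $\Lambda_{\sigma_i}$ with its filtration reduces to de Rham cohomology in characteristic $p$.

By proposition~\ref{module}~(1) we have $q_{\sigma_i}=q_{\sigma_i}\circ\alpha\beta$. So the form induced by $\bar q_{\sigma_i}$ on $\gr^{k(\sigma_i)}$ is the pullback under $\beta$ of a nonzero form $q_i$ on $E^{k(\sigma_i)}(\bar x(\sigma_i))$. By section~\ref{sec:divided}, relation \eqref{relation} says that the restriction of $\bar q_{\sigma_{i+1}}$ to $E(\bar x(\sigma_i))$ is a nonzero multiple of $q_i\circ\kappa_{k(\sigma_i)}$. After rescaling, the $q_i$ form a chain.
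\end{proof}

\subsection{Conclusion}
By \eqref{balance}, the sums $k(\sigma_0)+\dots+k(\sigma_r)$ have average zero. Each of them is at least $-w(r+1)$. By lemma~\ref{tochains} and proposition~\ref{chains}, those with $\bar x(\sigma)\notin D_v$ are at least $1$. Hence $\bar x(\sigma)\in D_v$ for a proportion at least
\[ \delta=\frac1{1+w(r+1)} \]
of all embeddings $\sigma$. The point $x(\sigma)$ only depends on the restriction of $\sigma$ to $K(A[n],\mu_n)$, so we may count embeddings of this field instead.

This holds for every $\iota$. For fixed $\sigma$, as the restriction of $\iota$ to $\mu_n$ varies, the exponent $a$ runs once through $(\bbZ/n)^\times$. Averaging, we find a place $v$, and a place of $\Qb$ above it, at which $a\gamma x_\chi$ reduces into $D_v$ for a proportion $\ge\delta$ of all pairs $(a,\gamma)$.

By \eqref{smallp} and the bound on $\deg D_v$, proposition~\ref{orbits} applies with some $t\le(2+\omega(n))^c$. It gives a nonzero endomorphism of norm $\le(2+\omega(n))^c$ that kills $x_\chi$. So $\chi$ is not $c$-general. \qed

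\appendix

\section{Linear conditions on Galois images}\label{app}

We prove lemma~\ref{spread}. For a prime $\ell$ and a finite extension $L/K$, let $R_L\subset\End(T_\ell B)$ be the $\bbZ_\ell$-span of the image of $\Gal(\Qb/L)$, and put $R=R_K$. We claim that
\begin{equation}\label{algebra}
MR\subset R_L\quad\text{for some positive integer }M\le(2[L:K])^c.
\end{equation}
Indeed, view a basis of $B[\ell^i]$ as a point of $B^{2g}$, and apply lemma~\ref{isogeny} for $B^{2g}$ to the $R_L$-module that it generates. The middle term in that lemma is stable under $\Gamma$, so $MR\subset R_L+\ell^i\End(T_\ell B)$. Some $M$ occurs for infinitely many $i$, which proves the claim.

The condition $u(\gamma x)=0$ splits into one condition for each prime. These conditions are independent by our choice of $K$ in section~\ref{sec:models}. Let $\ell^b$ be the exact power of $\ell$ dividing $m$, with $b\ge1$. The condition at $\ell$ implies $l(\gamma)\equiv0\bmod\ell^b$ for some surjective linear form $l\colon R\to\bbZ_\ell$. Let $\mu$ be the proportion of $\gamma$ satisfying this congruence. We bound it in two ways.

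\emph{First bound.} Suppose $\mu\ge1/t$ for an integer $t\ge2$. Apply lemma~\ref{translates} to the action of $\Gamma$ on $R/\ell R$ by left multiplication, the orbit of $1$, and the kernel of $l$. We get a subspace of this kernel which contains a unit of $R/\ell R$ and is stable under $R_L$, for some $L$ with $[L:K]\le t^c$. By \eqref{algebra} this forces $\ell\mid M$, so $\ell\le t^c$. Hence
\[ \mu\;\le\;c\,\ell^{-1/c}. \]

\emph{Second bound.} Let $L=K(B[\ell^2])$, so that $M\le\ell^c$ in \eqref{algebra}. Choose at most $4g^2$ elements $\gamma_i\in\Gal(\Qb/L)$ that span $R_L$. For each $\gamma\in\Gamma$ we have $|l(\gamma\gamma_i)|\ge\ell^{-c}$ for some $i$, where $|\cdot|$ is the $\ell$-adic absolute value. Write $\gamma_i=\exp(\ell^2\xi)$ with $\xi\in\End(T_\ell B)$ and consider
\[ l(\gamma\gamma_i^y)=\sum_{j\ge0}\frac{\ell^{2j}}{j!}\,l(\gamma\xi^j)\,y^j,\qquad y\in\bbZ_\ell. \]
For such an $i$ this series has Gauss norm $\ge\ell^{-c}$.

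By the Cayley--Hamilton theorem, the maximum of $|l(\gamma\xi^j)|$ is attained for some $j<2g$. The valuation of $\ell^{2j}/j!$ lies between $j$ and $2j$, so the series has Weierstrass degree $<4g$. Assume $b>c$. By Weierstrass preparation, the set of $y$ where the series vanishes modulo $\ell^b$ is covered by $4g$ balls of radius $\ell^{(c-b)/4g}$. Integrating over the cosets of the closed subgroup generated by $\gamma_i$, and summing over $i$, gives
\[ \mu\;\le\;16g^3\,\ell^{(c-b)/4g}. \]

We use the second bound for $b\ge2c$ and the first one otherwise. This gives $\mu\le c\,\ell^{-2\theta b}$ for a constant $\theta>0$. For all $\ell$ outside a fixed finite set the right side is at most $\ell^{-\theta b}$. Multiplying over the primes dividing $m$ proves the lemma. \qed

\end{document}
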